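\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\def\eps{\varepsilon}
\def\fo{\mathfrak{o}}
\def\fg{\mathfrak{g}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Sharp bounds for local triple products on $\mathrm{GL}_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the local factor in the triple product formula can be on unit vectors, for any three generic representations in the range of convergence and over any local field of characteristic zero. The answer is precise up to a logarithm in the non-archimedean case and an arbitrarily small power in the archimedean case. We also give an upper bound that is uniform in the field and in the vectors.
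\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Ichino's formula \cite{Ic} expresses the squared integral of three automorphic forms on $\GL_2$ as a ratio of $L$-values times a product of local factors. Upper bounds for these factors convert subconvexity into equidistribution, while lower bounds convert estimates for periods into subconvexity.

The factors have been computed for many special vectors (see e.g.\ \cite{Wa, BHMWW}). For general unit vectors $v_j \in \pi_j$, Nelson \cite[Theorem 1]{Ne} bounded them by
\[
  C(\pi_1 \times \tilde\pi_1)^{-1/4}\, C(\pi_2 \times \tilde\pi_2)^{-1/4}
\]
times a power of the dimension of the span of the $K$-orbit of $v_3$. Here $C(\dotsb)$ is the analytic conductor. We show that the supremum over \emph{all} unit vectors, when nonzero, is essentially the reciprocal of
\[
  \max\Bigl( C(\pi_1 \times \pi_2 \times \pi_3)^{1/6},\ \max_j C(\pi_j \times \tilde\pi_j)^{1/2} \Bigr).
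\]
We also replace the power in Nelson's estimate by a logarithm, show that this logarithm is needed, and extend the estimate to the whole range of convergence.

\subsection{Notation and setup}\label{sec:setup}
Let $F$ be a local field, $G := \PGL_2(F)$, and $K$ the standard maximal compact subgroup. Measures are as in \cite[\S2.3]{Ne}, so $\vol(K) = 1$ for non-archimedean $F$. We write $\dim Kv$ for the dimension of the span of $Kv$.

A generic irreducible unitary representation of $\GL_2(F)$ is either square-integrable, or a principal series $\chi_1 \boxplus \chi_2$ with $\chi_i$ unitary, or a complementary series $\chi|.|^{\sigma} \boxplus \chi|.|^{-\sigma}$ with $0 < \sigma < 1/2$. It is \emph{$\vartheta$-tempered} unless it is of the last kind with $\sigma > \vartheta$. Throughout, $\pi_1, \pi_2, \pi_3$ are such representations, the product of their central characters is trivial, and $\pi_j$ is $\vartheta_j$-tempered, where $\vartheta_j \geq 0$ and
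\begin{equation}\label{eq:range}
  \vartheta_1 + \vartheta_2 + \vartheta_3 < 1/2.
\end{equation}
For triples $v = (v_j)$, $v' = (v_j')$ of unit vectors, we set
\[
  I(v,v') := \int_G \prod_{j=1,2,3} \langle g v_j, v_j' \rangle \, dg,
  \qquad M := \sup_{v,v'} |I(v,v')|.
\]
Condition \eqref{eq:range} cannot be relaxed: without it, the integral diverges for spherical vectors in representations with $\sigma = \vartheta_j$. We normalize conductors to be $\geq 1$, write $T(\pi) := C(\pi \times \tilde\pi)^{1/2}$, and put
\[
  T_j := T(\pi_j), \qquad T := \max_j T_j, \qquad
  Q := \max\bigl(T,\, C(\pi_1 \times \pi_2 \times \pi_3)^{1/6}\bigr).
\]

\subsection{Local triple product estimates}

\begin{theorem}\label{thm:sharp}
Suppose that $F$ has characteristic zero and that $M \neq 0$. If $F$ is non-archimedean, then
\[
  Q^{-1} \ll M \ll Q^{-1} \log 2Q.
\]
If $F$ is archimedean, then for each $\eps > 0$,
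\[
  Q^{-1-\eps} \ll M \ll Q^{-1+\eps}.
\]
The implied constants depend only on $F$, the $\vartheta_j$ and $\eps$.
\end{theorem}

When the field varies, as in the level aspect, one needs constants independent of $F$.

\begin{theorem}\label{thm:uniform}
For every local field $F$, with implied constants depending only on the $\vartheta_j$, we have
\begin{equation}\label{eq:unif1}
  M \ll \frac{\log 2T}{T}
\end{equation}
and
\begin{equation}\label{eq:unif2}
  I(v,v') \ll \frac{\log(2 \dim Kv_3 \cdot \dim Kv_3')}{(T_1T_2)^{1/2}}.
\end{equation}
\end{theorem}

The estimate \eqref{eq:unif2} contains \cite[Theorem 1]{Ne}. That result assumes $2\max(\vartheta_1,\vartheta_2) + \vartheta_3 < 1/2$ and has $(\dim Kv_3 \cdot \dim Kv_3')^{\Theta+\eps}$ in the numerator, with $\Theta = (\vartheta_1+\vartheta_2)/(1-2\vartheta_3)$.

\begin{example}
Let $F = \mathbb{R}$, and let the $\pi_j$ come from Maass forms with spectral parameters $r_j$. If each $|r_j|$ and each $|r_1 \pm r_2 \pm r_3|$ has size $T$, then $M = T^{-4/3+o(1)}$, whereas the bound of \cite{Ne} is at best $T^{-1}$.

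We also have $M = T^{-4/3+o(1)}$ when $\pi_1$ and $\pi_2$ are fixed. In that case, Bernstein--Reznikov \cite{BR} found $v_1, v_2$ for which the local factor, summed over an orthonormal basis of $\pi_3$, has size $T^{-5/3}$. It was suggested in \cite[\S1.3]{BJN} that this is best possible; Theorem \ref{thm:sharp} shows that other vectors do better. Lower bounds tailored to the amplification method may be found in \cite[\S3.6--3.7]{MV} and \cite{HMN}.
\end{example}

\begin{example}
None of the logarithms can be omitted. Fix a non-archimedean $F$, with maximal ideal $\mathfrak{p} = (\varpi)$ and residue field of size $q$. Let $\chi$ be a unitary character of conductor $\mathfrak{p}^{2n}$. Take $\pi_1 = \chi \boxplus 1$, $\pi_2 = \bar\pi_1$ and $\pi_3 = 1 \boxplus 1$, so that $Q = T = q^{2n}$. Let $J$ consist of the elements of $K$ that are diagonal modulo $\mathfrak{p}^n$; then $\vol(J) \asymp 1/T$.

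View induced vectors as functions on the lower unipotent subgroup, identified with $F$. For $1 \leq r \leq n$, take unit vectors
\[
  v_1 \propto 1_{\mathfrak{p}^n}, \qquad v_2 = \bar v_1, \qquad
  v_3(x) \propto |x|^{-1/2} 1_{q^{-r} < |x| < q^r}.
\]
Then $v_1$ is a $J$-eigenvector (the microlocal lift of \cite{Ne2}), $v_3$ is $J$-invariant, and $\dim Kv_3 \leq 2q^r$. The integrand of $I(v,v)$ is nonnegative. For $0 \leq m < r$, the double coset $J \operatorname{diag}(\varpi^m,1) J$ has volume $q^m \vol(J)$, and on it $|\langle gv_1,v_1\rangle|^2 = q^{-m}$ and $\langle gv_3,v_3\rangle \geq 1/2$. Hence $I(v,v) \gg r/T$. This matches \eqref{eq:unif2}, and for $r = n$ it gives $M \gg Q^{-1}\log Q$.
\end{example}

\begin{remark}
If $F$ is non-archimedean of characteristic zero and $T$ is attained by a square-integrable $\pi_j$, then the proof loses no logarithm, so $M \asymp 1/Q$ unless $M = 0$. Thus both non-archimedean bounds in Theorem \ref{thm:sharp} are attained. We do not treat the exponent $1/6$ uniformly in $F$ or in positive characteristic, and we have not replaced $Q^{\eps}$ by a logarithm in the archimedean case.
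\end{remark}

\subsection{Global triple product estimates}
Let $\pi_1,\pi_2,\pi_3$ be, for the moment, unitary cuspidal representations of $\GL_2$ over a fixed number field, with trivial product of central characters. Let $S$ be a finite set of places containing the archimedean places and all ramification. Let $\mathcal{P}$ be the supremum of $|\int_{[\PGL_2]} \varphi_1\varphi_2\varphi_3|^2$ over factorizable unit vectors unramified outside $S$, and set
\[
  \mathcal{L} := \frac{L^{(S)}(\tfrac12, \pi_1 \times \pi_2 \times \pi_3)}{\prod_j L^{(S)}(1, \ad \pi_j)}.
\]
Write $T_{\mathfrak p}, Q_{\mathfrak p}$ for the quantities $T, Q$ at the place $\mathfrak{p}$, and put $\mathcal{Q} := \prod_{\mathfrak{p} \in S} Q_{\mathfrak p}$.

\begin{theorem}
For some $c$ depending only on the number field,
\[
  \mathcal{P} \leq c^{|S|+1} \mathcal{L} \prod_{\mathfrak{p} \in S} \frac{\log 2T_{\mathfrak p}}{T_{\mathfrak p}}.
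\]
If $\mathcal{P} \neq 0$, then $\mathcal{Q}^{-1-\eps}\mathcal{L} \ll_{S,\eps} \mathcal{P} \ll_{S,\eps} \mathcal{Q}^{-1+\eps}\mathcal{L}$.
\end{theorem}

\begin{proof}
By \cite{BB}, we may take $\vartheta_j = 7/64$. We insert Theorems \ref{thm:uniform} and \ref{thm:sharp} into Ichino's formula, noting that $M = \sup_v |I(v,v)|$ by \eqref{eq:rankone} below.
\end{proof}

For $\pi_2 = \tilde\pi_1$, the case arising in quantum unique ergodicity, this bound does not depend on the $K$-type of the observable (compare \cite[Theorem 6]{Ne}).

\subsection{Reduction of the proof}\label{sec:reduction}
Theorem \ref{thm:uniform} is proved in \S\ref{sec:uniform}. For Theorem \ref{thm:sharp}, we order the representations so that $T = T_3$, and put
\[
  N := C(\pi_1 \times \pi_2 \times \pi_3)^{1/6}/T, \qquad \text{so that } Q = T\max(1,N).
\]
Let $R := T^{\eps}$ if $F$ is archimedean. Otherwise, let $R$ be a constant, large in terms of the implied constants in \S\ref{sec:localized}--\ref{sec:nondeg}. We write $X \lesssim Y$ for $X \ll R^{O(1)}Y$, where the exponent is absolute. Let $B$ be a large absolute constant.

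\begin{proposition}\label{prop:nondeg}
If $M \neq 0$, $T$ is sufficiently large and $N \geq R^{10B}$, then $Q^{-1} \lesssim M \lesssim Q^{-1}\log T$.
\end{proposition}

\begin{proposition}\label{prop:deg}
If $M \neq 0$, and either $T \ll 1$ or $N \leq R^{10B}$, then $M \gtrsim 1/T$.
\end{proposition}

In the situation of Proposition \ref{prop:deg} we have $Q \lesssim T$, so \eqref{eq:unif1} supplies the upper bound. The two propositions therefore imply Theorem \ref{thm:sharp}. They are proved in \S\ref{sec:nondeg} and \S\ref{sec:deg}.

We use localized vectors (\S\ref{sec:localized}), in the spirit of the orbit method of Howe \cite{Ho2} and Nelson--Venkatesh \cite{NV}. The main point is the shape of the localization. We construct vectors $u_j$ concentrated on long thin boxes, for which $|I(u,u)| \gtrsim 1/Q$. Multiplicity one then reduces the upper bound to an estimate for $I(v,u)$, which follows from how translates of these boxes intersect. The Cauchy--Schwarz step in that estimate is modelled on Li's bound with exponent $1/6$ for trilinear oscillatory integrals \cite{Li} (see also \cite{Xi}).

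\section{Preliminaries}

\subsection{Notation}
We write $|.|$ for the normalized absolute value of $F$, extended to $\bar F$, and $\|X\|$ for the largest absolute value of an entry of a matrix $X$. If $F$ is non-archimedean, then $\fo$ is its ring of integers, $q$ is the size of the residue field, and $\psi$ is an unramified additive character. Otherwise $q := e$ and $\psi(x) := e^{2\pi i \tr_{F/\mathbb{R}} x}$. We denote by $n(x)$ and $\bar n(x)$ the upper and lower unipotent matrices, and set $a(y) := \operatorname{diag}(y,1)$. In $G$, we put $H(g) := |y|$ for $g \in n(x)a(y)K$, and $\operatorname{ht}(g) := \max(|y|,|y|^{-1})$ for $g \in Ka(y)K$.

Using \eqref{eq:range}, we fix exponents $p_j$ with
\begin{equation}\label{eq:pj}
  0 < 1/p_j < 1/2 - \vartheta_j, \qquad 1/p_1 + 1/p_2 + 1/p_3 = 1.
\end{equation}

\subsection{Plancherel measure}\label{sec:plancherel}
A function $\Phi$ on $\GL_2(F)$ that has a unitary central character and is square-integrable on $G$ has an expansion $\int \tr(\pi(g)\hat\Phi(\pi))\,d\pi$. Let $\|\Phi\|_*$ be the essential supremum of the operator norms of the $\hat\Phi(\pi)$. If $\varphi$ is continuous, positive definite and square-integrable, with the inverse central character, then $\hat\varphi \geq 0$, and so
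\begin{equation}\label{eq:pairing}
  \Bigl| \int_G \Phi\varphi \Bigr| \leq \|\Phi\|_*\, \varphi(1).
\end{equation}

The explicit Plancherel formula (see \cite{AP, HII}) gives the following, with absolute implied constants. A square-integrable $\pi$ has formal degree $d(\pi) \asymp T(\pi)$. Along a family $\pi_t = \chi_1|.|^{it} \boxplus \chi_2|.|^{-it}$, where $t$ is taken modulo $2\pi/\log q$ in the non-archimedean case, the Plancherel measure is $\asymp \mu(t)\log q\,dt$, where
\[
  \mu(t) := |\gamma(0, \eta|.|^{2it}, \psi)|^2, \qquad \eta := \chi_1/\chi_2.
\]
The map $t \mapsto \pi_t$ is at most two-to-one, and $T(\pi_0) \asymp C(\eta)$. If $\eta$ is ramified (nontrivial on $\{|y| = 1\}$), then $\mu(t) \asymp C(\eta|.|^{2it})$. If $\eta = 1$, then $\mu(t) \asymp |1-q^{2it}|^2$ for non-archimedean $F$, and $\mu(t) \asymp \min(t^2, |t|^{[F:\mathbb{R}]})$ for archimedean $F$.

\subsection{Trilinear forms}
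In the rest of this section, $F$ has characteristic zero and implied constants may depend on $F$. Invariant trilinear forms on $\pi_1 \otimes \pi_2 \otimes \pi_3$ are unique up to scalars \cite{Pr, Lo}. Since $I$ is invariant in each argument, we get
\begin{equation}\label{eq:rankone}
  |I(v,v')|^2 = |I(v,v)|\,|I(v',v')|.
\end{equation}

Suppose that $\pi_3 = \chi_1 \boxplus \chi_2$ is a principal series. Realize $\pi_1, \pi_2$ in their Whittaker models for $\psi, \bar\psi$, normed by integration over the $a(y)$. Norm $\pi_3$ by integration over the $\bar n(x)$. By \cite[Lemma 3.4.2]{MV}, for $v = (W_1,W_2,f)$ we have
\begin{equation}\label{eq:RS}
  |I(v,v)| \asymp \Bigl| \int_F \int_{F^\times} (W_1W_2)(a(y)\bar n(x))\, f(\bar n(x))\, \chi_1(y)|y|^{-1/2}\, d^\times y\, dx \Bigr|^2.
\end{equation}
The polarized identity continues analytically to the range \eqref{eq:range}, and expresses $I$ as a product of two nonzero Rankin--Selberg functionals. In particular, $M \neq 0$ unless all $\pi_j$ are square-integrable.

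\subsection{Parameters and conductors}
To each $\pi$ we attach $\nu \in \bar F$, with $\lambda := \nu^2 \in F$.

Suppose $F$ is archimedean. Then $\pi$ is a subquotient of the representation induced by some $(\chi_1,\chi_2)$, and we write $(\chi_1/\chi_2)(e^x)$ as $e^{4\pi i\nu x}$ (for $\mathbb{R}$) or $e^{4\pi i(\nu x + \nu'\bar x)}$ (for $\mathbb{C}$). For the discrete series of weight $k$, this gives $\lambda = -(k-1)^2/16\pi^2$.

Suppose $F$ is non-archimedean, and let $x$ range over a fixed small ball. If $\pi = \chi_1 \boxplus \chi_2$ (possibly complementary), choose $\nu \in F$ with $(\chi_1/\chi_2)(e^x) = \psi(2\nu x)$. If $\pi$ is a supercuspidal attached to a character $\chi$ of a quadratic extension $E$, choose a traceless $\nu \in E$ with $\chi(e^x) = \psi(2\nu x)$ for traceless $x$. The remaining $\pi$ are special, or have parameter with projective image $A_4$ or $S_4$. We call these \emph{small}, together with the preceding supercuspidals for which $|\nu|$ is below a large constant. For small $\pi$ we reset $\nu := 0$. There are finitely many small $\pi$ up to twist.

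\begin{lemma}\label{lem:cond}
We have $T(\pi) \asymp 1 + |\nu|$ and
\[
  C(\pi_1 \times \pi_2 \times \pi_3)^{1/2} \asymp \prod_{\pm,\pm} (1 + |\nu_1 \pm \nu_2 \pm \nu_3|).
\]
If $\pi$ has central character $\omega$ and $\eta$ is a unitary character with $(\eta^2/\omega)(e^x) = \psi(2\mu x)$, then $C(\pi \otimes \eta^{-1}) \asymp \prod_\pm (1 + |\mu \pm \nu|)$.
\end{lemma}

\begin{proof}
For archimedean $F$, this is immediate from the $\Gamma$-factors. Otherwise, let $F'$ be the compositum of the finitely many extensions of $F$ of degree at most $24$. Restriction to the Weil group of $F'$ raises conductors to the power $[F':F]$, up to bounded factors. The parameter of $\pi$ restricts to a sum of two characters, whose ratio is $e^x \mapsto \psi(\tr_{F'/F} 2\nu x)$ on a fixed ball. Hence the squares of the constituents of the triple product are given by the same formula, with $\pm\nu_1 \pm \nu_2 \pm \nu_3$ in place of $\nu$. Squaring a character changes its conductor by a bounded factor. This proves the displayed estimate, and the other two follow in the same way.
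\end{proof}

We set
\[
  \Delta := \prod_{\pm,\pm}(\nu_1 \pm \nu_2 \pm \nu_3) = (\lambda_2 - \lambda_1 - \lambda_3)^2 - 4\lambda_1\lambda_3,
\]
which is symmetric in the $\lambda_j$. Lemma \ref{lem:cond} gives
\begin{equation}\label{eq:Delta}
  |\Delta| \ll (TN)^3 \ll |\Delta| + T^3, \qquad N^3 \ll T.
\end{equation}

\subsection{The archimedean Kirillov model}\label{sec:kirillov}
Let $\fg := \mathfrak{sl}_2(F)$, with pairing $(X,Y) := \tr XY$. We regard $\xi^2$ as a scalar for $\xi \in \fg$, and write $g\xi$ for the adjoint action.

Let $F$ be archimedean. The smooth Kirillov model of $\pi$ contains $C_c^\infty(F^\times)$. On a disc in $F^\times$, we multiply its elements by $|y|^{-1/2}$ and a branch of $\omega(y)^{-1/2}$, so that the norm becomes that of $L^2(F)$, up to a constant. Then $X \in \fg$ acts by $2\pi i$ times the Weyl quantization of $\tr_{F/\mathbb{R}}(\Xi(y,p),X)$, where $p$ is dual to $y$ under $\psi$ and
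\begin{equation}\label{eq:Xi}
  \Xi(y,p) := \begin{pmatrix} yp & \lambda/y - yp^2 \\ y & -yp \end{pmatrix}.
\end{equation}
Indeed, this is clear for upper triangular $X$, and the action of the remaining generator is determined by the Casimir eigenvalue. We call $(\Xi,X)$ the symbol of $X$.

\section{Bounds uniform in the field}\label{sec:uniform}
Here we prove Theorem \ref{thm:uniform}. No implied constant in this section depends on $F$.

\subsection{Wave packets}
Realize the family $\pi_t$ of \S\ref{sec:plancherel} on a fixed subspace of $L^2(K)$, so that $\pi_t(g)f(k) = H(kg)^{it}\pi_0(g)f(k)$. For a Schwartz function $b$ and continuous families of unit vectors $f_t, f_t'$, consider
\[
  \Phi(g) = \int_{\mathbb{R}} b(t) \langle \pi_t(g)f_t, f_t' \rangle\, dt.
\]
Put $\beta := |b|$ for archimedean $F$, and $\beta(t) := (\log q)^{-1}\sum_{n \in \mathbb{Z}} |b(t + 2\pi n/\log q)|$ otherwise. Reading off $\hat\Phi$, we get
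\begin{equation}\label{eq:packet}
  \|\Phi\|_* \ll \sup_t \frac{\beta(t)}{\mu(t)}, \qquad
  \|\Phi\|_2^2 \ll \int_{\mathbb{R}} |b(t)| \frac{\beta(t)}{\mu(t)}\, dt.
\end{equation}

Write $\kappa(u) := \int b(t)e^{itu}\,dt$ and $gf := \pi_0(g)f$. The choice $f_t = f|f|^{2it}$, $f_t' = f'|f'|^{2it}$ turns $\Phi$ into
\[
  \phi^\kappa(g) := \int_K gf \cdot \overline{f'} \cdot \kappa\bigl(\log|gf/f'|^2\bigr)\, dk,
\]
where the integrand is zero if $gf \cdot f' = 0$. This last definition makes sense for more general $\kappa$, and $\phi^1$ is the matrix coefficient. If $|x/y|^2 = e^u$, then $|xy| \leq e^{-|u|/2}(|x|^2+|y|^2)$. Hence
\begin{equation}\label{eq:sup}
  \|\phi^\kappa\|_\infty \leq 2\sup_u |\kappa(u)|e^{-|u|/2}.
\end{equation}
We fix a nonnegative $\kappa_1 \in C_c^\infty(\mathbb{R})$ equal to $1$ on $[-1,1]$.

\subsection{Matrix coefficient bounds}
For fixed $F$, the next lemma is a known form of the Kunze--Stein phenomenon. We include a proof for the sake of uniformity. It adapts Cowling's interpolation argument \cite{Co} and the spectral radius argument of \cite{CHH, SW}.

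\begin{lemma}\label{lem:KS}
Let $\phi$ be a matrix coefficient of unit vectors in a $\vartheta$-tempered $\pi$. If $1/p < 1/2 - \vartheta$, then $\|\phi\|_p \ll_{p,\vartheta} 1$.
\end{lemma}

\begin{proof}
First let $f, f' \geq 0$ be unit vectors in $1 \boxplus 1$. For $m \in \mathbb{R}$, let $\Phi_m := \phi^{\kappa_1(\cdot - m)}$. Let $m' := m \pm 2\log q$, with the sign of $m$. The function $b$ attached to $\Phi_m - \Phi_{m'}$ contains the factor $1 - q^{\mp 2it}$, so \eqref{eq:packet} gives $\|\Phi_m - \Phi_{m'}\|_2 \ll 1$. Interpolating with \eqref{eq:sup} and summing the telescoping series, we get $\|\Phi_m\|_p \ll e^{-|m|(1/2-1/p)}$. For $0 \leq \sigma \leq \vartheta$, it follows that
\begin{equation}\label{eq:positive}
  \Bigl\| \int_K (gf)^{1+2\sigma} (f')^{1-2\sigma}\, dk \Bigr\|_p
  \ll \sum_{m \in \mathbb{Z}} e^{\sigma m}\|\Phi_m\|_p \ll 1.
\end{equation}
Taking $\sigma = 0$ and replacing vectors by their absolute values, we obtain the lemma for the principal series. For square-integrable $\pi$, it follows from $d(\pi) \gg 1$.

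There remains $\pi = |.|^\sigma \boxplus |.|^{-\sigma}$. Let $1/r := 1/2 + \sigma$, and let $r', p'$ be the dual exponents. We apply \eqref{eq:positive} to $|f|^{r/2}$ and $|f'|^{r'/2}$. This shows that, for $\varphi \in C_c(G)$, the operator $\pi(\varphi)$ has norm $O(\|\varphi\|_{p'})$ on $L^r(K)$. Let $A := \pi(\varphi)^*\pi(\varphi)$, and let $v$ be a smooth unit vector. The functional $\langle \cdot, v\rangle$ is continuous on $L^r(K)$, so
\[
  \|\pi(\varphi)v\|^2 \leq \limsup_{n \to \infty} \langle A^nv,v\rangle^{1/n} \ll \|\varphi\|_{p'}^2.
\]
We conclude by duality.
\end{proof}

By \eqref{eq:pj} and H\"older's inequality, the integral $I(v,v')$ converges absolutely and is $O(1)$. Since the inequalities in \eqref{eq:pj} are strict, the same bound holds if some of the absolute values of the three factors are raised to the power $1-\delta$, for a small fixed $\delta > 0$.

\begin{lemma}\label{lem:regular}
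Let $T(\pi) \geq T_0$, a large absolute constant. Let $\phi$ be a matrix coefficient of unit vectors in $\pi$, and let $X \geq 2$. There is a function $\Phi$ with
\[
  \|\Phi\|_* + \|\Phi\|_2^2 \ll \frac{\log X}{T(\pi)}, \qquad
  \|\phi - \Phi\|_p \ll_p X^{-\delta(p)} \quad (2 < p \leq \infty),
\]
where $\delta(p) > 0$. Moreover, $\int_{\operatorname{ht}(g) \leq X} |\phi|^2 \ll \log X/T(\pi)$.
\end{lemma}

\begin{proof}
If $\pi$ is square-integrable, take $\Phi = \phi$. Otherwise, $\pi = \pi_0$ is a principal series. Let $b$ correspond to $\kappa(u) = \kappa_1(u/\log X)$. If $\eta$ is unramified, then $F$ is archimedean and $\eta = |.|^{-2it_0}$ with $|t_0| \geq 1$; in that case we multiply $b$ by $(1-t/t_0)^2$.

In all cases, the resulting $\kappa$ is bounded and equals $1$ on $[-\log X, \log X]$. Also $\|b\|_1 \ll 1$, and $\beta/\mu \ll \log X/T(\pi)$ by \S\ref{sec:plancherel}. So \eqref{eq:packet} gives the first bound for $\Phi := \phi^\kappa$. The difference $\phi - \Phi = \phi^{1-\kappa}$ is $O(X^{-1/2})$ by \eqref{eq:sup}. It is also dominated by a matrix coefficient of $1 \boxplus 1$, so Lemma \ref{lem:KS} gives the second bound.

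Finally, the wave packet with the same $b$ and with constant families $f_t = f$, $f_t' = f'$ agrees with $\phi$ where $\operatorname{ht}(g) \leq X$. Applying \eqref{eq:packet} to it gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:uniform}}
Write $\phi_j := \langle gv_j,v_j'\rangle$. For \eqref{eq:unif1}, we may assume that $T = T_3 \geq T_0$. By Lemma \ref{lem:KS} and polarization, $\phi_1\phi_2$ is a linear combination of four bounded, square-integrable, positive definite functions. We apply Lemma \ref{lem:regular} to $\phi_3$, and then use \eqref{eq:pairing} and H\"older's inequality:
\[
  I(v,v') \ll \|\Phi\|_* + \|\phi_3 - \Phi\|_{p_3} \ll \frac{\log X}{T} + X^{-\delta(p_3)}.
\]
Taking $X$ to be a large fixed power of $T$ gives \eqref{eq:unif1}.

If $\min(T_1,T_2) < T_0$, then \eqref{eq:unif2} follows from \eqref{eq:unif1}. Otherwise, Lemma \ref{lem:regular} gives
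\[
  \int_{\operatorname{ht}(g) \leq X} |\phi_1\phi_2| \ll (T_1T_2)^{-1/2}\log X.
\]
Put $d := \dim Kv_3 \cdot \dim Kv_3'$. We have $|\phi_3| \leq 1$, and $\phi_3(g) \ll d^{1/2}\operatorname{ht}(g)^{-1/p_3}$ by \cite[Lemma 9.1]{Ve}. We use the first bound for $\operatorname{ht}(g) \leq (2d)^{p_3}$, and the second on dyadic ranges beyond that. This gives \eqref{eq:unif2}. \qed

\section{Localized vectors}\label{sec:localized}
From now on, $F$ has characteristic zero, implied constants may depend on $F$, $\vartheta_j$ and $\eps$, and the conventions of \S\ref{sec:reduction} are in force. \emph{Negligible} means $O_A(T^{-A})$ for every $A$ if $F$ is archimedean, and zero otherwise.

\subsection{Definition and first properties}
A \emph{box} is a set $L = \{\sum c_kX_k : |c_k| \leq 1\}$, where $(X_k)$ is a basis of $\fg$. Its dual is the box $L^* := \{\zeta : |(\zeta,X)| \leq 1 \text{ for } X \in L\}$ in the non-archimedean case, and the convex set with the same definition otherwise. For $r > 0$, we define $rL$ and $rL^*$ by replacing the bound $1$ with $r$.

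Let $\xi \in \fg$. A unit vector $u \in \pi$ is \emph{$(\xi,L)$-localized} if, for all $X \in L$:
\begin{itemize}
\item (non-archimedean case) $\pi(\exp X)u = \psi((\xi,X))u$;
\item (archimedean case) $\|D(X)^mu\| \ll_m 1$ for each $m$, where $D(X) := \pi(X) - 2\pi i\tr_{F/\mathbb{R}}(\xi,X)$.
\end{itemize}
The translate $gu$ is then $(g\xi,gL)$-localized.

\begin{lemma}\label{lem:support}
\begin{enumerate}[(i)]
\item If $u$ is $(\xi,L)$-localized, then $\langle gu,u\rangle$ is negligible unless $g(\xi + RL^*)$ meets $\xi + RL^*$. For non-archimedean $F$, one may replace $R$ by $1$.
\item Let $F$ be non-archimedean, and let $u_j \in \pi_j$ be $(\xi_j,L_j)$-localized. If an invariant trilinear form is nonzero on $(u_1,u_2,u_3)$, then there are $\zeta_j \in \xi_j + L_j^*$ with sum zero.
\end{enumerate}
\end{lemma}

\begin{proof}
In the non-archimedean case, compare characters on $L \cap gL$ or on $\bigcap L_j$, and note that the dual of an intersection of lattices is the sum of the duals.

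In the archimedean case, $(L \cap gL)^* \subseteq L^* + gL^*$ by the bipolar theorem. If the two sets in (i) are disjoint, there is thus an $X \in L \cap gL$ with $\tr_{F/\mathbb{R}}(g\xi - \xi, X) \geq R^{1/2}$. The spectral measures of $u$ and $gu$ for $\pi(X)$ are then concentrated, up to negligible tails, on disjoint intervals.
\end{proof}

\begin{lemma}\label{lem:count}
Let $\xi = \left(\begin{smallmatrix} 0 & * \\ t & 0 \end{smallmatrix}\right)$, and let $Y \geq 1$ with $Y/|t|$ sufficiently small. There is an operator $P$ on $\pi$, with $\|P\|_{\mathrm{HS}}^2 \ll Y^2/|t|$, that has the following property. If $u$ is $(\xi',L)$-localized, where $\|\xi' - \xi\| \leq Y$ and $L \supseteq \{\|X\| \leq R/Y\}$, then $Pu - u$ is negligible.
\end{lemma}

\begin{proof}
Work in the Kirillov model $L^2(F^\times)$, and let $C_0$ be a large constant. Let $P'$ be multiplication by the indicator function of $|y - t| \leq C_0Y$. Let $P''$ be the Mellin projection onto the characters $\eta$ with $C(\eta^2/\omega) \leq C_0Y$. These are spectral projections for the upper unipotent and diagonal subgroups of $\SL_2(F)$, so each fixes $u$ up to a negligible error. The first set has multiplicative measure $O(Y/|t|)$, and the second has dual measure $O(Y)$. The squared Hilbert--Schmidt norm of $P := P'P''$ is the product of these measures.
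\end{proof}

\subsection{Existence in the non-archimedean case}

\begin{lemma}\label{lem:exist}
For non-archimedean $F$, there is a nonzero $c \in 2\fo$ with the following property. Let $\pi$ have parameter $\lambda$, let $\xi^2 = \lambda$, and let $L$ be a lattice with
\[
  L \subseteq c\,\mathfrak{sl}_2(\fo), \qquad [L,L] \subseteq cL, \qquad (\xi,[L,L]) \subseteq 2\fo, \qquad \xi \notin L^*.
\]
Then $\pi$ contains a $(\xi,L)$-localized vector.
\end{lemma}

\begin{proof}
For small $c$, the Campbell--Hausdorff formula shows that $J := \exp L$ is a group and that $\theta(\exp X) := \psi((\xi,X))$ is a character of $J$.

Suppose $\pi = \chi_1 \boxplus \chi_2$. Conjugate the pair $(\xi,L)$ so that $\xi$ is upper triangular with diagonal $(\nu,-\nu)$. Elements of $L$ have small eigenvalues, so $\theta$ agrees with the inducing character on the intersection of $J$ with the Borel subgroup $\mathcal{B}$. Hence there is a $\theta$-eigenvector supported on $\mathcal{B}J$.

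Suppose $\pi$ is small. There are finitely many such $\pi|_{\SL_2}$, so we may assume that the local character expansion \cite{Ho1} holds on $L$. It writes the character as a constant plus a positive multiple of the Fourier transform of the invariant measure on the regular nilpotent orbit. Since $\xi \notin L^*$, the multiplicity of $\theta$ is a positive multiple of the measure of $\xi + L^*$. That measure is positive, because $\xi$ is regular nilpotent.

In the remaining case, $\pi$ is attached to $(E,\chi)$ and $|\nu|$ is large. Let $a$ belong to a fixed set of representatives for $F^\times$ modulo norms from $E$. Equip $E^2$ with the symplectic form $\{w,w'\} := a\tr_{E/F}(w_1\bar w_2' - w_2\bar w_1')$. Let $\varrho(w)$ be the Heisenberg operators, and let $\mathbf{r}$ be the Weil representation of $\SL_2(F) \times E^1$. Thus
\[
  \varrho(w)\varrho(w') = \psi(\tfrac12\{w,w'\})\varrho(w+w'), \qquad
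  \mathbf{r}(h)\varrho(w)\mathbf{r}(h)^{-1} = \varrho(hw).
\]
The $\chi$-isotypic part of $\mathbf{r}$ embeds in $\pi|_{\SL_2}$ \cite[\S1, \S4]{JL}. So it suffices to show that the character $\theta \otimes \chi$ of $J \times E^1$ occurs in $\mathbf{r}$.

Choose $a$ and $w$ with $aw_2\bar w_2 = \xi_{21}$ and $aw_1\bar w_2 = \xi_{11} + \nu$. For $A = (X,x)$ in the Lie algebra of $\SL_2(F) \times E^1$, direct computation gives
\begin{equation}\label{eq:moment}
  \tfrac12\{Aw,w\} = (\xi,X) + 2\nu x.
\end{equation}
Fix an $E^1$-stable lattice $\Lambda \subset E^2$ with $\{\Lambda,\Lambda\} \subseteq 4\fo$. Let $P_0$ be the projection onto the nonzero, finite-dimensional space of $\varrho(\Lambda)$-invariants. For $h \in J \times E^1$, consider
\[
  \tau(h) := \tr\bigl(\mathbf{r}(h)\varrho(w)P_0\varrho(-w)\bigr)
  = \psi(\tfrac12\{hw,w\})\tr\bigl(\varrho(hw-w)\mathbf{r}(h)P_0\bigr).
\]
This vanishes unless $hw - w$ lies in the lattice dual to $\Lambda$. As $w$ is large and $c$ is small, that condition forces $h = \exp A$ with $A$ as small as we wish. Then $\mathbf{r}(h)P_0 = P_0$, and the last trace is $\operatorname{rank}(P_0)$ if $hw - w \in \Lambda$, and zero otherwise. If $hw - w \in \Lambda$, then $Aw \in \Lambda$, so
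\[
  \{hw,w\} - \{Aw,w\} = -\sum_{k \geq 2} \{A^{k-1}w, Aw\}/k! \in 2\fo.
\]
By \eqref{eq:moment}, $\tau$ is therefore $\theta \otimes \chi$ times a nonnegative function that is positive near the identity. Its integral against $\overline{\theta \otimes \chi}$ is nonzero, as required.
\end{proof}

\subsection{Cells}\label{sec:cells}
We record a special case, which gives variants of the vectors of \cite{HNS, Ne2}. Let $F$ be non-archimedean. Choose $t_j = s_j^{-2}$ with $|t_j|$ comparable to a large constant multiple of $T_j$, and set
\[
  \xi_j^0 := \begin{pmatrix} 0 & \lambda_j/t_j \\ t_j & 0 \end{pmatrix}, \qquad
  L_j := c\bigl(\fo\,\xi_j^0/t_j + s_j\,\mathfrak{sl}_2(\fo)\bigr).
\]
Lemma \ref{lem:exist} gives a $(\xi_j^0,L_j)$-localized $u_j^0 \in \pi_j$. Its translates span the smooth vectors. We call $g(\xi_j^0 + L_j^*)$ the \emph{cell} of $gu_j^0$. Each $\zeta \in L_j^*$ satisfies $\|\zeta\| \ll T_j^{1/2}$ and $(\zeta,\xi_j^0) \ll T_j$. Hence
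\begin{equation}\label{eq:cell}
  \zeta^2 = \lambda_j + O(T_j) \quad \text{for every $\zeta$ in a cell of $\pi_j$}.
\end{equation}

\section{The nondegenerate range}\label{sec:nondeg}
Here we prove Proposition \ref{prop:nondeg}. By \eqref{eq:Delta}, we have $|\Delta| \asymp (TN)^3$. Put $\rho := |\Delta|^{1/2}/T^2$, so that $T\rho^2 \asymp N^3$ and $T^{-1/2} \ll \rho \ll 1$.

\subsection{A triangle}

\begin{lemma}
There are $\xi_j \in \fg$ with $\xi_j^2 = \lambda_j$ and $\xi_1 + \xi_2 + \xi_3 = 0$.
\end{lemma}

\begin{proof}
Suppose that the Hilbert symbol $(\lambda_3,\Delta)_F$ is $1$. Then there are anticommuting $\xi_3, n \in \fg$ with $\xi_3^2 = \lambda_3$ and $n^2 = \Delta$, and we may take
\begin{equation}\label{eq:triangle}
  \xi_1 := \frac{(\lambda_2 - \lambda_1 - \lambda_3)\xi_3 + \xi_3n}{2\lambda_3}, \qquad \xi_2 := -\xi_1 - \xi_3.
\end{equation}
It remains to compute the symbol, which is trivial for $F = \mathbb{C}$.

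If $F = \mathbb{R}$ and the symbol is $-1$, then $\lambda_3, \Delta < 0$, and $4\lambda_j\lambda_3 \geq |\Delta|$ for $j = 1,2$. So all $\lambda_j$ are large and negative, and the $\pi_j$ are discrete series, of weights $k_j$, say. The condition $\Delta < 0$ says that the $k_j - 1$ satisfy the strict triangle inequalities. Each weight is then less than the sum of the other two, and there is no invariant trilinear form \cite[\S9]{Pr}. This contradicts $M \neq 0$.

If $F$ is non-archimedean, then Lemma \ref{lem:support}(ii) gives $\zeta_j$ with sum zero that satisfy \eqref{eq:cell}. The matrices $\zeta_3$ and $[\zeta_1,\zeta_3]$ anticommute. Their squares are $\lambda_3 + O(T)$ and $\Delta + O(T^3)$, which lie in the square classes of $\lambda_3$ and $\Delta$. So the symbol is $1$.
\end{proof}

We use the solution \eqref{eq:triangle}. Choose $t \in F$ with $|t| \asymp T$, and conjugate so that $\xi_3 = \left(\begin{smallmatrix} 0 & \lambda_3/t \\ t & 0 \end{smallmatrix}\right)$. We may also assume that $\|n\| \asymp |\Delta|^{1/2}$. This is automatic if $\xi_3^\perp$ is anisotropic; otherwise, the centralizer of $\xi_3$ lets us balance the two isotropic coordinates of $n$. Put
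\[
  x_j := \xi_j/t, \qquad z := n/t^2 = [x_1,x_2] = [x_2,x_3] = [x_3,x_1].
\]
Then $z$ is orthogonal to the $x_j$, and
\[
  \|z\| \asymp \rho, \qquad |(z,z)| \asymp \rho^2, \qquad \rho \ll \|x_j\| \ll 1.
\]
The Gram matrix of $x_1, x_2$ has bounded entries and determinant of size $\rho^2$.

Let $|Y|_0$ be the maximum norm of $Y \in \fg$ in the basis $x_1, x_2, z$. The identity $[X,[Y,W]] = 2(X,Y)W - 2(X,W)Y$ shows that $[x_j,z]$ is a bounded linear combination of $x_1$ and $x_2$, with $|[x_3,z]|_0 \asymp 1$. In particular, $|[Y,Y']|_0 \ll |Y|_0|Y'|_0$.

\subsection{A box and its translates}
Choose $h_1, h_2 \in F$ with
\[
  |h_1| \asymp R^{-B}/N, \qquad h_1h_2\,t\,(z,z) = 1.
\]
Then $|h_2| \asymp R^B/N^2$, and each of $h_1$, $h_2/h_1$, $h_1^2/h_2$ is $O(R^{-3B})$. Put $X_j := h_1x_j$ and $Z := h_2z$. Let $L$ be the box spanned by $X_1, X_2, Z$. Its volume is
\[
  V \asymp |h_1^2h_2|\rho^2 \asymp R^{-B}/Q.
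\]
We have $[L,L] \subseteq O(R^{-3B})L$. For $i \neq j$, we have
\begin{equation}\label{eq:brackets}
  (\xi_j,[X_1,X_2]) = (\xi_j,[X_j,Z]) = 0, \qquad (\xi_j,[X_i,Z]) = \pm 1.
\end{equation}
Set $h := R^B/N$, and
\[
  S_j := \{g \in G : g(\xi_j + RL^*) \text{ meets } \xi_j + RL^*\}.
\]

\begin{lemma}\label{lem:geom}
There are constants $c_1 > 0$ and $C_1$ for which the following hold.
\begin{enumerate}[(i)]
\item Let $\delta \leq c_1$. Suppose that, for $j = 1,2$, the element $g$ carries some point of the ball $|\zeta - x_j|_0 \leq \delta$ into that ball. Then $g = \exp Y$ with $|Y|_0 \ll \delta$.
\item Let $i \neq j$ and $Y = ax_j + bx_i + cz$, with $|Y|_0 \leq c_1$ and $\exp Y \in S_j$. Then $b \ll h$ and $c \ll h(h + |a|)$.
\item $S_1 \cap S_2 \subseteq \exp(R^2L)$.
\item Let $j \in \{1,2\}$. Let $k, k' \in S_j$ and $m, m' \in S_3$ be exponentials of elements with $|\cdot|_0 \leq c_1$. If $km' = mk'$ and $|\log m|_0 > C_1h$, then $|\log k|_0, |\log k'|_0 \ll h$.
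\end{enumerate}
\end{lemma}

\begin{proof}
(i) The two given points and their bracket form a basis within $O(\delta)$ of $x_1, x_2, z$, and so do their images. Thus $\operatorname{Ad}(g) = 1 + O(\delta)$ in this basis. Its logarithm is a derivation $\ad Y$ of norm $O(\delta)$, and $g = \exp Y$. The coordinates of $Y$ along $x_1, x_2$ can be read off from the $z$-coordinates of $[Y,x_1]$ and $[Y,x_2]$. The last coordinate can be read off from $[Y,x_3]$, since $|[z,x_3]|_0 \asymp 1$.

(ii) Write $e^{\ad Y}(\xi_j + \zeta') = \xi_j + \zeta$ with $\zeta, \zeta' \in RL^*$. Then
\[
  [Y,\xi_j] = \frac{\ad Y}{e^{\ad Y} - 1}\bigl(\zeta - e^{\ad Y}\zeta'\bigr).
\]
The transposes of the operators on the right are $1 + O(|Y|_0)$ for the norm $|\cdot|_0$. The pairings of $\zeta, \zeta'$ with $x_1, x_2$ are $O(R/|h_1|)$, and with $z$ they are $O(R/|h_2|)$. The left side pairs with $z$ and $x_i$ to give $\pm b/h_1h_2$ and $\pm c/h_1h_2$, respectively. Hence
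\begin{equation}\label{eq:bc}
  b \ll R|h_1|, \qquad c \ll R|h_2| + R|h_1|\,|Y|_0,
\end{equation}
which implies (ii).

(iii) Inverting the Gram matrix shows that $|\zeta/t|_0 \ll R|h_1|$ for $\zeta \in RL^*$. By (i), an element of $S_1 \cap S_2$ is $\exp Y$ with $|Y|_0 \ll R|h_1|$. By \eqref{eq:bc}, the $z$-coordinate of $Y$ is $O(R|h_2|)$.

(iv) We use the basis $x_j, x_3, [x_j,x_3]$. Let $a, a'$ be the $x_j$-coordinates of $\log k, \log k'$. Let $b, b'$ be the $x_3$-coordinates of $\log m, \log m'$. Put $\alpha := \max(h,|a|,|a'|)$ and $\beta := \max(h,|b|,|b'|)$. By (ii),
\[
  \log k = (a, O(h), O(h\alpha)), \qquad \log m = (O(h), b, O(h\beta)),
\]
and similarly for $k', m'$. We expand $km' = mk'$ by the Campbell--Hausdorff formula and compare coordinates:
\[
  a - a',\ b - b' \ll h + \alpha\beta, \qquad
  ab' + a'b \ll (h + \alpha\beta)(\alpha + \beta).
\]
Here $\alpha, \beta \ll c_1$, and $\beta/h$ is large by hypothesis. If $\alpha/h$ were also large, then the first estimates would give $|ab' + a'b| \asymp \alpha\beta$. For small $c_1$, this contradicts the second. Thus $\alpha \ll h$.
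\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:test}
There are $(\xi_j,2L)$-localized vectors $u_j \in \pi_j$ with $|I(u,u)| \gg V$.
\end{lemma}

\begin{proof}
For any such vectors, Lemma \ref{lem:support}(i) shows that $\langle gu_j,u_j\rangle$ is negligible outside $S_j$. By Lemma \ref{lem:geom}(iii) and the remark after Lemma \ref{lem:KS}, we may restrict the integral $I(u,u)$ to $\exp(R^2L)$, with negligible error. Put $\sigma_j(Y) := \psi(-(\xi_j,Y))\pi_j(\exp Y)$. Since $\sum \xi_j = 0$, the integrand at $\exp Y$ is $\prod_j \langle \sigma_j(Y)u_j,u_j\rangle$. Below, $i$ denotes an index different from $j$.

\emph{Non-archimedean case.} Lemma \ref{lem:exist} applies to $\xi_j$ and $\fo X_1 + \fo X_2 + 2\fo Z$. For its last hypothesis, note that the Gram determinant gives $\max_k |(x_j,x_k)| \gg \rho^2$, so that $\max_k |(\xi_j,X_k)| \gg 1/|h_2|$.

The resulting vector lies in the space fixed by $\sigma_j(R^{-3}L)$. By the Campbell--Hausdorff formula, the $\sigma_j(Y)$ with $Y \in R^2L$ preserve this space, and satisfy there
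\[
  \sigma_j(Y)\sigma_j(Y') = \psi\bigl(\tfrac12(\xi_j,[Y,Y'])\bigr)\sigma_j(Y+Y').
\]
By \eqref{eq:brackets}, the $\sigma_j(Y)$ with $Y \in L$ commute. We may therefore take our vector to be an eigenvector of $\sigma_j(\fo Z)$ as well. Applying $\sigma_j(sX_i)$ for a suitable $s \in \frac12\fo$, we obtain a vector $u_j$ fixed by both $\sigma_j(\fo X_1 + \fo X_2)$ and $\sigma_j(\fo Z)$.

Now $\langle \sigma_j(Y)u_j,u_j\rangle = 0$ unless $(\xi_j,[Y,L]) \subseteq \fo$. For $j = 1,2$ together, this forces $Y \in L$. If $Y = Y' + cZ \in L$ with $Y' \in \fo X_1 + \fo X_2$, then the integrand is $\prod_j \psi(-\frac12(\xi_j,[Y',cZ])) = 1$. Hence $I(u,u) = \vol(\exp L)$.

\emph{Archimedean case.} After a temporary conjugation by an element of $K$, we may assume that the lower left entries of $z$ and the $\xi_j$ are comparable to their norms. For small $s \in F$, consider
\[
  \xi(s) := e^{s\ad x_i}\xi_j = \xi_j \pm stz + O(|s|^2T\rho).
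\]
In the notation \eqref{eq:Xi}, we have $\xi(s) = \Xi(y(s),p(s))$, where
\[
  y(s) = y(0) + rs(1 + O(s)), \qquad |r| \asymp T\rho \ll |y(0)|.
\]
Thus $s$ is a bounded analytic function of $(y - y(0))/r$ on a fixed disc. Define $S$ by $S'(y(s)) = p(s)$. To a smooth function $f(w)$ supported where $|h_1w|$ is small, we attach the vector
\[
  |rh_1|^{-1/2}\,\psi(S(y))\,f\bigl((y - y(0))/rh_1\bigr)
\]
in the model of \S\ref{sec:kirillov}. This map is an isometry. Since $\Xi(y,p+p')$ is the conjugate of $\Xi(y,p)$ by $n(p')$, the symbol of $D(X)$ in the variable $w$ and its dual $p$ is
\[
  (\xi(s) - \xi_j, X) + \frac{p}{rh_1}[\xi(s),X]_{21} - \frac{p^2}{(rh_1)^2}\,y(s)X_{21},
  \qquad s = h_1w(1 + O(h_1w)).
\]
We use $[\xi(s),x_i]_{21} = -y'(s)$ and $(\xi(s) - \xi_j,\xi_j) = -(\xi(s) - \xi_j)^2$. The symbols for $X_i$, $X_j$ and $Z$ are then, respectively,
\begin{gather*}
  -p + O(h_1w)\,p + O(h_2)\,p^2, \\
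  O(h_1^2w^2/h_2) + O(h_1w)\,p + O(h_2)\,p^2, \\
  \pm w + O(h_1w^2) + O(h_2/h_1)\,p + O(h_2^2/h_1)\,p^2.
\end{gather*}
Let $D_0$ be the linear family of operators with symbols $-p$, $0$, $\pm w$ at $X_i, X_j, Z$. For $X \in L$, the difference $D(X) - D_0(X)$ has order at most two. Its coefficients are $O(R^{-B}(1+|w|)^2)$, and by Cauchy's estimate so are their derivatives.

Let $f_0$ be the standard Gaussian. Let $u_j$ be the unit vector obtained from $f_0$ after a smooth cutoff at $|w| \asymp 1/|h_1|$. By the preceding estimates, $u_j$ is localized. For $Y \in R^2L$, Duhamel's formula gives
\[
  \langle \sigma_j(Y)u_j,u_j\rangle = \langle e^{D_0(Y)}f_0,f_0\rangle + O(R^{O(1)-B}),
\]
where the $O(1)$ is independent of $B$. The cutoff has negligible effect here, since $1/|h_1| \gg R^{11B}$. The main term is a Gaussian in the coordinates of $Y$ along $X_i$ and $Z$. It is positive everywhere, and $\gg 1$ on $L$. Taking $B$ large, we get $|I(u,u)| \gg V$.
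\end{proof}

Since $V \gtrsim 1/Q$, this proves the lower bound in Proposition \ref{prop:nondeg}.

\subsection{The upper bound near the identity}
We keep the vectors $u_j$. Given $v_j \in \pi_j$, put $F_j(g) := |\langle v_j, gu_j\rangle|$. Let $U := \{\exp Y : |Y|_0 \leq c_0\}$, where the constant $c_0$ is small in terms of $c_1$. Then $\vol(U) \asymp \rho^2$.

\begin{lemma}\label{lem:local}
We have $\int_U F_1F_2F_3 \lesssim V\prod_j \|v_j\|$.
\end{lemma}

\begin{proof}
We may assume that the $v_j$ are unit vectors. We use Schur's test in the form
\begin{equation}\label{eq:schur}
  \int |\langle v,w_x\rangle|^2\,dx \leq \|v\|^2 \sup_x \int |\langle w_x,w_{x'}\rangle|\,dx'.
\end{equation}
The integral in the lemma is the inner product of $v_3$ with $\int_U c(g)\,gu_3\,dg$, for some function $c$ with $|c| = F_1F_2$. Up to a negligible error, its square is therefore at most
\[
  \iint_{\substack{g,g' \in U \\ g^{-1}g' \in S_3}} F_1F_2(g)\,F_1F_2(g')\,dg\,dg'.
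\]
Call such a pair \emph{near} if $|\log(g^{-1}g')|_0 \leq C_1h$, and \emph{far} otherwise. By Lemma \ref{lem:geom}(ii),
\begin{equation}\label{eq:smallvol}
  \vol\{\exp Y \in S_j : |Y|_0 \ll h\} \ll h^4\rho^2 \lesssim V.
\end{equation}
The near pairs thus contribute $\lesssim V\int_U (F_1F_2)^2$. This is $\lesssim V^2$, by Lemma \ref{lem:geom}(iii) and \eqref{eq:schur} for the vectors $gu_1 \otimes gu_2$.

By Cauchy--Schwarz, the far pairs contribute at most
\[
  \prod_{j=1,2} \Bigl( \iint_{\text{far}} F_j(g)^2F_j(g')^2\,dg\,dg' \Bigr)^{1/2}.
\]
We apply \eqref{eq:schur} to $v_j \otimes v_j$ and the vectors $gu_j \otimes g'u_j$. The vectors attached to two far pairs $(g,g')$ and $(gk,g'k')$ have negligible inner product unless $k, k' \in S_j$. In that case, Lemma \ref{lem:geom}(iv) applies with $m = g^{-1}g'$ and $m' = k^{-1}mk'$. It confines both $k$ and $k'$ to the set in \eqref{eq:smallvol}. Each of the two double integrals is therefore $\lesssim V^2$.
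\end{proof}

\subsection{Summation over translates}
By \eqref{eq:rankone} and Lemma \ref{lem:test}, we have $M \ll V^{-1}\sup_v |I(v,u)|^2$. The next lemma therefore completes the proof of Proposition \ref{prop:nondeg}.

\begin{lemma}
For unit vectors $v_j$, we have $\int_G F_1F_2F_3 \lesssim V(\log T)^{1/2}$.
\end{lemma}

\begin{proof}
Since the $u_j$ are localized, there is a set $\Gamma \subset U$ of $T^{O(1)}$ elements such that each $gu_j$ with $g \in U$ lies within $T^{-10}$ of some $\gamma u_j$ with $\gamma \in \Gamma$. Let $E_j$ be the spectral projection of $\sum_\gamma \langle \cdot,\gamma u_j\rangle\gamma u_j$ for the interval $[T^{-20},\infty)$. It has rank $T^{O(1)}$, and:
\begin{enumerate}[(a)]
\item $\|gu_j - E_jgu_j\| \leq 2T^{-10}$ for $g \in U$;
\item each unit vector in its range is a linear combination of the $\gamma u_j$, with coefficients at most $T^{20}$.
\end{enumerate}

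Put $a_j(x) := \|E_jx^{-1}v_j\|$. We write the integral over $G$ as $\vol(U)^{-1}\int_G\int_U F_1F_2F_3(xg)\,dg\,dx$. By (a) and Lemma \ref{lem:KS}, replacing each $gu_j$ by $E_jgu_j$ costs $O(T^{-10})$. Lemma \ref{lem:local}, applied to the vectors $E_jx^{-1}v_j$, then reduces us to showing that
\begin{equation}\label{eq:goal}
  \int_G a_1a_2a_3 \ll \rho^2(\log T)^{1/2}.
\end{equation}

Each $a_j$ is bounded by a sum of $T^{O(1)}$ absolute values of matrix coefficients. Let $\Omega := \{x : a_3(x) \geq T^{-A}\}$, with $A$ a large constant. By Lemma \ref{lem:KS} and the remark following it, $\vol(\Omega) \leq T^{O(1)}$, and the complement of $\Omega$ contributes $T^{O(1)-\delta A} \ll \rho^2$. It now suffices to prove that
\begin{equation}\label{eq:two}
  \int_\Omega (a_1a_2)^2 \ll \rho^2, \qquad \int_\Omega a_3^2 \ll \rho^2\log T.
\end{equation}

Let $E := E_1 \otimes E_2$. Schur's test bounds the first integral by $\sup_x \int_\Omega \|Ex^{-1}x'E\|\,dx'$. By (b), $\|EgE\|$ is negligible unless $g \in US_jU^{-1}$ for both $j = 1,2$. By Lemma \ref{lem:geom}(i), such $g$ have the form $\exp Y$ with $|Y|_0 \ll c_0$, and so form a set of volume $O(\rho^2)$. This gives the first bound in \eqref{eq:two}.

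For $g \in U$, the vector $gu_3$ is $(g\xi_3,2gL)$-localized, and $\|g\xi_3 - \xi_3\| \ll c_0T\rho$. By \eqref{eq:triangle}, the box $2gL$ contains a ball for $\|\cdot\|$ of radius $\gg |h_2|\rho \asymp 1/(|h_1|T\rho)$. Hence Lemma \ref{lem:count} applies with $Y \asymp c_0T\rho$. By (b), the resulting $P$ satisfies $\|Pe\| \geq 1/2$ for all unit vectors $e$ in the range of $E_3$. Thus
\[
  \operatorname{rank} E_3 \leq 4\|P\|_{\mathrm{HS}}^2 \ll T\rho^2.
\]
Now $a_3^2$ is a sum of $\operatorname{rank} E_3$ squared matrix coefficients of $\pi_3$. By Lemma \ref{lem:regular}, with $X$ a large power of $T$, each has integral $O(T^{-1}\log T)$ over $\Omega$. This gives the second bound in \eqref{eq:two}, and hence \eqref{eq:goal}.
\end{proof}

\section{The degenerate range}\label{sec:deg}
It remains to prove Proposition \ref{prop:deg}. Twisting the $\pi_j$ by characters with trivial product, we may assume that their central characters $\omega_j$ lie in a fixed finite set.

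The triples with $T \ll 1$ then fall into finitely many compact families. In each family, every $\pi_j$ is either a fixed square-integrable representation or varies among principal and complementary series. On fixed $K$-finite vectors, $I$ is continuous in the parameters, so $M$ is lower semicontinuous. By the remark after \eqref{eq:RS}, either the family is a single point or $M$ is nowhere zero on it. This settles the case $T \ll 1$.

We now assume that $T$ is large and $N \leq R^{10B}$. By \eqref{eq:Delta}, we have $\Delta \lesssim T^3$.

\subsection{Principal series}
Let $\pi_3 = \chi_1 \boxplus \chi_2$, so that $\nu_3 \in F$. We use a twisted form of the test vectors of \cite[\S3.6]{MV}. Choose unitary characters $\eta_1, \eta_2$ with $\eta_1\eta_2\chi_1 = 1$. We may write $(\eta_j^2/\omega_j)(e^x) = \psi(2\mu_jx)$ with $\mu_1 + \mu_2 + \nu_3 = 0$. We choose $\eta_1$ so that
\[
  \mu_1 = \frac{\lambda_2 - \lambda_1 - \lambda_3}{2\nu_3} + O(1).
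\]
Then, for $j = 1,2$,
\begin{equation}\label{eq:mu}
  \mu_j \ll T, \qquad \mu_j^2 - \lambda_j = \Delta/4\lambda_3 + O(T) \lesssim T.
\end{equation}
Define $W_j$ by $W_j(a(y)) = \eta_j(y)\varphi(y)$. Here $\varphi = 1_{\fo^\times}$ in the non-archimedean case, and $\varphi$ is a fixed nonnegative bump function near $1$ otherwise. At $x = 0$, the $y$-integral in \eqref{eq:RS} (without the factor $f$) is a positive constant. We claim that it is nearly the same for all $|x| \leq \delta$, where $\delta \gtrsim 1/T$.

In the non-archimedean case, Lemma \ref{lem:cond} and \eqref{eq:mu} give $C(\pi_j \otimes \eta_j^{-1}) \lesssim T$. In the Kirillov model of this twist, $1_{\fo^\times}$ is a linear combination of the translates of the newvector by $a(\varpi^{-m})$, $m = 0,1,2$. So $W_j$ is invariant under $\bar n(x)$ for $|x| \leq \delta$.

In the archimedean case, we factor out $\eta_j$. By \eqref{eq:Xi}, the generator of $\bar n(x)$ then has symbol
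\[
  x\bigl((\lambda_j - \mu_j^2)/y \mp 2\mu_jp - yp^2\bigr).
\]
By \eqref{eq:mu}, its coefficients are $O(1/R)$ on the support of $\varphi$ for a suitable $\delta \gtrsim 1/T$. Expand $\bar n(x)W_j$ by Taylor's formula to a large fixed order. The nonconstant terms are supported within $\operatorname{supp}\varphi$ and are $o(1)$. The remainder is smaller than any prescribed power of $1/T$ in any prescribed Sobolev norm. Its contribution is controlled by the bound
\[
  W(a(y)) \ll T^{O(1)}\,\mathcal{S}(W)\,\min(|y|^{1/p_j},|y|^{-1}),
\]
where $\mathcal{S}$ is a fixed Sobolev norm \cite[\S3.2.3]{MV}; note that $1/p_1 + 1/p_2 > 1/2$. This proves the claim.

We take $x \mapsto f(\bar n(x))$ to be a nonnegative, $L^2$-normalized bump function on $|x| \leq \delta$. Then \eqref{eq:RS} gives $M \gg \delta \gtrsim 1/T$.

\subsection{Square-integrable representations}
Let $\pi_3$ be square-integrable. Since $M \neq 0$, there is an isometric intertwiner $\iota$ from $\bar\pi_3$ to the Hilbert tensor product $\pi_1 \otimes \pi_2$. Schur orthogonality and multiplicity one give
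\[
  I(v,v) = d(\pi_3)^{-1}\,|\langle v_1 \otimes v_2, \iota\bar v_3\rangle|^2.
\]
As $d(\pi_3) \asymp T$, it suffices to find a unit vector $w$ in the image of $\iota$, and unit vectors $v_1, v_2$, with
\begin{equation}\label{eq:overlap}
  |\langle v_1 \otimes v_2, w\rangle| \gtrsim 1.
\end{equation}

\subsection{The real case}
Let $\pi_3$ have weight $k \asymp T$, and let $w$ be a lowest weight vector, of weight $k$. Write $w = \sum_m c_m\, e_m \otimes e'_{k-m}$ in terms of unit weight vectors. Then $P_m := |c_m|^2$ is a probability distribution. With a suitable normalization of the lowering operator, the images of $e_m$ and $e'_{k-m}$ have squared norms
\[
  A(m) := (m-1)^2 + 16\pi^2\lambda_1, \qquad A'(m) := (k-m-1)^2 + 16\pi^2\lambda_2.
\]
Since the lowering operator kills $w$, we get
\[
  P_{m+2}A(m+2) = P_mA'(m).
\]
In particular, $P_m = O(|m|^{-k})$ as $|m| \to \infty$, so the sums below converge.

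Write $A(m) - A'(m) = 2(k-2)(m - m_0)$. Summing the recursion over $m$ shows that the distribution has mean $m_0$. Summing it against $m + 2 - m_0$ shows that the variance $\sigma^2$ satisfies
\[
  (k-2)\sigma^2 = \sum_m P_mA(m) = A(m_0) + \sigma^2.
\]
Direct computation gives $A(m_0) \ll |\Delta|/T^2 + T \lesssim T$. Thus $\sigma^2 \lesssim 1$. By Chebyshev's inequality, some $P_m \gtrsim 1$, which is \eqref{eq:overlap}.

\subsection{The non-archimedean case}
Here $\lambda_3$ is not a square, and $\Delta \ll T^3$, since $R$ is a constant. Take $w := \iota\bar u_3^0$, with notation as in \S\ref{sec:cells}. Put $\kappa := (\lambda_1 - \lambda_2 - \lambda_3)/2\lambda_3$. Interchanging $\pi_1$ and $\pi_2$ replaces $\kappa$ by $-1-\kappa$, so we may assume that $|\kappa| \asymp 1$.

Suppose that $\langle g_1u_1^0 \otimes g_2u_2^0, w\rangle \neq 0$. By Lemma \ref{lem:support}(ii), the cells of $g_1u_1^0$, $g_2u_2^0$ and $u_3^0$ contain points $\zeta_1, \zeta_2, \zeta_3$ with sum zero. By \eqref{eq:cell},
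\[
  \zeta_2 = (\kappa + O(1/T))\zeta_3 + \zeta', \qquad \zeta' \perp \zeta_3, \qquad
  (\zeta')^2 = -\frac{\Delta + O(T^3)}{4\zeta_3^2} \ll T.
\]
After division by $t_3$, the element $\zeta_3$ lies in a fixed compact set of regular elliptic elements. Its orthogonal complement is thus uniformly anisotropic, so $\|\zeta'\| \ll T^{1/2}$. Hence
\[
  \zeta_2 = \kappa\xi_3^0 + O(T^{1/2}).
\]
It follows that $T_2 \asymp T$, and that $\zeta_2/t_3$ also lies in a fixed compact set of regular elliptic elements. Its conjugate $g_2^{-1}\zeta_2/t_3$ is bounded, so $g_2$ lies in a fixed compact subset of $G$. Therefore $g_2u_2^0$ is fixed by the operator $P$ of Lemma \ref{lem:count}, taken with $\xi = \kappa\xi_3^0$ and $Y \asymp T^{1/2}$. The fixed space of $P$ has dimension at most $\|P\|_{\mathrm{HS}}^2 \ll 1$.

View $w$ as an operator from $\pi_2$ to $\bar\pi_1$ of Hilbert--Schmidt norm one. We have shown that it kills every translate of $u_2^0$ outside a space of bounded dimension. These translates span a dense subspace, so the operator has bounded rank, and hence norm $\gg 1$. This is \eqref{eq:overlap}. The proofs of Proposition \ref{prop:deg} and Theorem \ref{thm:sharp} are complete.

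\end{document}
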